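\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cc}{{\mathbb C}}
\newcommand{\pp}{{\mathbb P}}
\newcommand{\rr}{{\mathbb R}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\kk}{{\Bbbk}}
\newcommand{\Oo}{{\mathcal O}}
\newcommand{\Ss}{{\mathcal S}}
\newcommand{\Gg}{{\mathcal G}}
\newcommand{\ttt}{{\mathfrak t}}
\newcommand{\Dref}{{\mathbb D}^{\rm ref}}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\tr}{tr}

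\begin{document}

\title[Refined dual boundary complex]{The refined dual boundary complex of a $GL_n$ character variety is a PL sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C_1,\ldots ,C_k$ be arbitrary conjugacy classes in $GL_n(\cc)$, and let $M$ be the variety of irreducible local systems with these local monodromies on a punctured surface of any genus. We prove that the Goldman volume form of $M$ has logarithmic poles, and that their dual complex is PL homeomorphic to the standard sphere of dimension $\dim M-1$. For semisimple classes on the punctured sphere, we also show that the symplectic birational type of $M$ is determined by its dimension, the greatest common divisor of the multiplicities, and a root of unity.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a variety with a rational volume form $\Omega$. Pass to a smooth projective model on which the divisor of $\Omega$ has simple normal crossings. If all poles are simple, we call $\Omega$ \emph{logarithmic}, and the dual complex of the polar divisor is the \emph{refined dual boundary complex} $\Dref(X,\Omega)$. By de Fernex, Koll\'ar and Xu \cite{dFKX}, it is well defined up to PL homeomorphism. The ordinary dual boundary complex is only a homotopy type.

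Let $S$ be an oriented surface of genus $h$ with $k\geq 1$ punctures. We study the variety $M=M(S;C_1,\ldots ,C_k)$ of irreducible rank $n$ local systems on $S$ whose local monodromies lie in given conjugacy classes $C_i$. Closed surfaces are included by taking $k=1$ and $C_1=\{1\}$. The variety $M$ is smooth, of dimension
$$d=(2h-2)n^2+\sum_i\dim C_i+2 .$$
It carries Goldman's symplectic form $\omega$, hence the volume form $\Omega=\omega^{d/2}$.

Simpson \cite[Theorem 1.1]{Simpson} proved that for $h=0$ and very generic classes in $SL_2(\cc)$, the dual boundary complex of $M$ is homotopy equivalent to $S^{d-1}$. In \cite[\S 1.2]{Simpson} he records the stronger expectation that the refined complex is a PL sphere. We prove this in all ranks and genera, with no hypothesis on the classes.

\begin{theorem}\label{main}
Let $C_1,\ldots ,C_k$ be any conjugacy classes in $GL_n(\cc)$ such that $M$ is nonempty and $d>0$. On each connected component $M^0$ of $M$ the form $\Omega$ is logarithmic, and there is a PL homeomorphism
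$$\Dref(M^0,\Omega)\cong S^{d-1}.$$
\end{theorem}

There is in fact only one component, by Shu \cite{Shu}. The theorem determines the dual complex of every log Calabi--Yau compactification (Corollary \ref{logcy}), and it implies Simpson's theorem (Section \ref{sec-cy}).

The essential case is the sphere, where there may be no curve to cut along. Suppose the $C_i$ are semisimple, with eigenvalues $c_{ij}$ of multiplicities $\mu_{ij}$. Define integers $m,g$ and an $m$-th root of unity $\zeta$ by
\begin{equation}\label{invariants}
m=\gcd(\mu_{ij}),\qquad d=m^2(2g-2)+2,\qquad \zeta=\prod_{i,j}c_{ij}^{\,\mu_{ij}/m}.
\end{equation}
The number $g$ is an integer because $\dim C_i=n^2-\sum_j\mu_{ij}^2$ is an even multiple of $m^2$.

\begin{theorem}\label{birat}
Suppose $h=0$, the $C_i$ are semisimple, and $M$ is nonempty. Then $M$ is irreducible, and up to symplectic birational equivalence it depends only on $(m,g,\zeta)$. If $m=1$ it is equivalent to $\Sym^g(\Gm^2)$, and if $g=1$ to $\Gm^2$, in each case with a constant multiple of the standard form.
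\end{theorem}

\subsection{Strategy of the proof}

Links in a PL sphere are PL spheres. Consequently the conclusion of Theorem \ref{main}, unlike its topological analogue, passes from the total space of a family to a special fiber. This reduces us to semisimple classes with very general eigenvalues (Section \ref{sec-vary}).

For $h=0$ we combine the monodromy matrices into one matrix polynomial. Its spectral sheaf lives on a rational surface $Y$, away from an anticanonical cycle, and the Goldman form becomes the Mukai form (Sections \ref{sec-spectral} and \ref{sec-integral}). We twist this sheaf to have Euler characteristic $-m$ and take a universal extension, which has rank $m$. After a further twist, the extension generically descends to $\pp^2$. The resulting moduli problem on $\pp^2$ remembers only $(m,g,\zeta)$, and this gives Theorem \ref{birat} (Section \ref{sec-plane}).

We may then exchange the given sphere for a four-punctured one which does have a good curve to cut along. In positive genus we cut the handles instead. Ordering the eigenvalues along the cuts gives a Galois cover with Fenchel--Nielsen coordinates. We show that its Galois group acts on the cone over the refined complex as a linear group generated by rotations, up to PL conjugacy. The quotient is then a PL Euclidean space (Section \ref{sec-FN}).

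\subsection{Relation with other work}

Su \cite{SuCell} extended Simpson's homotopy equivalence to generic semisimple classes in $GL_n$, one of which is regular. He also constructed log Calabi--Yau compactifications for generic classes \cite{SuCY}. When one class is regular, his open torus gives the PL statement as well. Rank two is treated in \cite{FF,AB}, and the closed torus in \cite{MMS}.

The closest work is that of Huang and Su \cite{HS}, who prove a form of the geometric $P=W$ conjecture of \cite{KNPS,Simpson} for reductive groups. For closed curves they obtain a PL sphere, by sewing pairs of pants on an ordered cover. For punctured curves with generic eigenvalues they construct, analytically, a homeomorphism from the refined complex to the link of a graded cone. They leave nongeneric eigenvalues aside. For $GL_n$, Theorem \ref{main} removes the genericity hypothesis and determines the PL type. The PL type does not follow from the homeomorphism type, since spheres of dimension at least five have triangulations that are not PL. Our proof uses no nonabelian Hodge theory.

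Several ideas are borrowed. Rains \cite{RainsHitchin} describes local systems with three or four punctures by sheaves on anticanonical surfaces. Hurtubise and Markman \cite{HM} relate Sklyanin brackets to sheaves on surfaces. The case $m=1$ of Theorem \ref{birat} is a version of Sklyanin's separation of variables, as in \cite{HM,RainsHitchin}; the point of that theorem is the case $m\geq 2$. Its statement is modelled on the classification of moduli of bundles by King and Schofield \cite{KingSchofield}, and the universal extension is that of Lazarsfeld and Mukai \cite{Lazarsfeld}. The Weyl group quotient of Section \ref{sec-FN} generalizes the surface ${\bf Q}$ of \cite{Simpson}; compare \cite{MMS,HS} and the Weyl group actions of \cite{GS}.

\section{Refined dual boundary complexes}\label{sec-refined}

We recall some standard facts; see \cite[Proposition 11]{dFKX} and \cite{KX,MN,MMS}. Let $X$ be irreducible of dimension $d$, with a nonzero rational $d$-form $\Omega$. We use normal crossings models on which all intersections of components of the divisor of $\Omega$ are connected or empty. If $\Omega$ is logarithmic on one such model, it has at most simple poles on every normal model.

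In that case the cone over $\Dref(X,\Omega)$ is the \emph{skeleton} $\Sk(X)=\Sk(X,\Omega)$. It consists of the real valuations of $\cc(X)$ that are monomial at the generic point of an intersection of polar components, together with the trivial valuation. This set does not depend on the model. The functions $v\mapsto v(f)$, for $f\in\cc(X)^*$, are piecewise linear on it, and finitely many of them embed it in a vector space. So its PL structure is also intrinsic. Multiples of divisorial valuations are dense in it.

\begin{definition}
The pair $(X,\Omega)$ is \emph{spherical} if $\Omega$ is logarithmic and $\Sk(X)$ is PL homeomorphic to $\rr^d$. The second condition is equivalent to $\Dref(X,\Omega)$ being PL homeomorphic to $S^{d-1}$.
\end{definition}

\begin{lemma}\label{rules}
{\rm (a)} If $\Omega$ is logarithmic, so is $\Omega\wedge\bigwedge d\log z_i$ on $X\times\Gm^r$. Its skeleton is $\Sk(X)\times\rr^r$, with the $v(z_i)$ as coordinates on $\rr^r$.

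{\rm (b)} Suppose $\cc(X')/\cc(X)$ is Galois with finite group $W$, and $\Omega'$ is the pullback of $\Omega$. Then $\Omega$ is logarithmic if and only if $\Omega'$ is. In that case restriction of valuations is a proper PL map identifying $\Sk(X)$ with $\Sk(X')/W$.
\end{lemma}
\begin{proof}
For (a), multiply a model of $X$ by $(\pp^1)^r$. For (b), let $E'$ be a divisorial valuation over $E$ with ramification index $e$. The Hurwitz formula gives ${\rm ord}_{E'}\Omega'+1=e({\rm ord}_E\Omega+1)$. This proves the first assertion, and shows that $E'$ lies in the skeleton exactly when $E$ does. Restriction is PL and homogeneous, and it keeps nontrivial valuations nontrivial. By density it is a proper surjection of skeleta. Finally, $W$ acts transitively on the extensions of a valuation.
\end{proof}

\begin{lemma}\label{special}
Let ${\mathcal X}$ be irreducible and smooth over a neighborhood of $0$ in the $s$-line, with a nowhere vanishing relative volume form $\Omega$. If $({\mathcal X},\Omega\wedge d\log s)$ is spherical, then so is $(X_0,\Omega)$ for each component $X_0$ of the fiber over $0$.
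\end{lemma}
\begin{proof}
Take a normal crossings model which agrees with ${\mathcal X}$ at the generic point of $X_0$. The closure of $X_0$ is a polar component, with residue $\pm\Omega$. The divisor of the residue is cut out by the other components, with the same coefficients. So $\Omega$ is logarithmic on $X_0$, and $\Dref(X_0,\Omega)$ is the link of a vertex in a PL sphere.
\end{proof}

A \emph{rotation} is an orthogonal transformation whose fixed space has codimension two.

\begin{theorem}[Lange \cite{Lange}]\label{lange}
If a finite group $W\subset O(N)$ is generated by rotations, then $\rr^N/W$ is PL homeomorphic to $\rr^N$.
\end{theorem}

Transpositions act on $(\rr^2)^e$ by rotations. So by Lemma \ref{rules}, any product of a torus and of varieties $\Sym^e(\Gm^2)$ is spherical for the standard volume form.

\section{Varying the conjugacy classes}\label{sec-vary}

From now on $\kk=\cc(s)$. We shall use classes whose eigenvalues lie in $\kk$, or in a finitely generated extension of it. Geometric statements over these fields follow from those over $\cc$ by the Lefschetz principle. A variety over $\kk$ with a volume form $\Omega$ is \emph{spherical over $\kk$} if it is geometrically irreducible and its total space over $\cc$ is spherical for $\Omega\wedge d\log s$.

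\begin{condition}\label{vg}
The $C_i$ are semisimple, with eigenvalues $c_{ij}\in\kk$ of multiplicities $\mu_{ij}$. Every integer vector $\mu'$ with $0\leq\mu'_{ij}\leq\mu_{ij}$ and $\prod c_{ij}^{\mu'_{ij}}=1$ is a rational multiple of $\mu$.
\end{condition}

This condition allows reducible local systems when $\zeta$ has order less than $m$. That is unavoidable, since $\zeta$ is constant in families.

\begin{proposition}\label{reduction}
To prove Theorem \ref{main}, it suffices to show that $M$ is spherical over $\kk$ whenever Condition \ref{vg} holds, $M\neq\emptyset$ and $d>0$.
\end{proposition}
\begin{proof}
Start with arbitrary complex classes. List the roots $c_{i1},c_{i2},\ldots$ of the minimal polynomial of $C_i$, with repetitions. For $A\in C_i$ put $V_0=\cc^n$, $V_j=(A-c_{ij})V_{j-1}$ and $\mu_{ij}=\dim V_{j-1}/V_j$. These numbers determine $C_i$.

Choose an integer vector $e$ with $e\cdot\mu=0$ such that $e_{ij}\neq e_{ij'}$ for $j\neq j'$, and $e\cdot\mu'\neq0$ for every integer vector $0\leq\mu'\leq\mu$ not proportional to $\mu$. This only excludes finitely many hyperplanes of $\mu^\perp$. Put $c_{ij}(s)=c_{ij}(1+s)^{e_{ij}}$.

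For fixed $i$, consider triples $(s,V_\bullet,A)$ where $s\neq-1$, the flag $V_\bullet$ has type $\mu_i$, and $(A-c_{ij}(s))V_{j-1}\subset V_j$. They form an affine bundle over the space of pairs $(s,V_\bullet)$. The open subset where all the inclusions are equalities is, near $s=0$, a smooth family of conjugacy classes $C_i(s)$ with $C_i(0)=C_i$. The generic members satisfy Condition \ref{vg}.

At an irreducible representation, the surface group relation defines a submersion to $SL_n$. So the varieties $M(S;C_\bullet(s))$ form a smooth family with a relative symplectic form. Its generic fiber is nonempty, hence spherical over $\kk$ by assumption. Apply Lemma \ref{special}.
\end{proof}

\section{Spectral sheaves}\label{sec-spectral}

In Sections \ref{sec-spectral}--\ref{sec-plane} we assume that $h=0$, that the classes are semisimple, and that $M\neq\emptyset$. Condition \ref{vg} is not assumed. Adding trivial classes if necessary, we have $r:=k-2\geq1$. A point of $M$ is an irreducible tuple $A_i\in C_i$ with $A_1\cdots A_k=1$, up to conjugation.

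Choose $u_2,\ldots ,u_{k-1}\in\cc^*$, multiplicatively independent modulo the group generated by the $c_{ij}$, and put
$$A(x)=A_1(1+u_2xA_2)\cdots(1+u_{k-1}xA_{k-1}).$$
This polynomial has degree $r$ and leading coefficient $uA_k^{-1}$, where $u=\prod u_i$.

Let $Y_0$ be the Hirzebruch surface compactifying the total space of $\Oo_{\pp^1}(r)$, with base coordinate $x$ and fiber coordinate $y$. Its toric boundary $D_0$ is the polar divisor of $\sigma=d\log x\wedge d\log y$. Let $F_0$ be the cokernel of
$$y-A(x):\Oo(-r-1)^n\rightarrow\Oo(-1)^n$$
on the total space. It is a pure one-dimensional sheaf on $Y_0$, with direct image $\Oo(-1)^n$ on $\pp^1$. Since the $A_i$ are semisimple,
\begin{equation}\label{restr}
F_0|_{D_0}\cong\bigoplus\Oo_{p_{ij}}^{\,\mu_{ij}} .
\end{equation}
Here $p_{1j}=(0,c_{1j})$ and $p_{ij}=(-1/(u_ic_{ij}),0)$ for $1<i<k$, while $p_{kj}$ is the point $y/x^r=u/c_{kj}$ over $x=\infty$. These points are distinct.

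Let $\pi:Y\rightarrow Y_0$ be their blow-up, with exceptional curves $E_{ij}$. The polar divisor $D$ of $\sigma$ on $Y$ is a cycle of rational curves, and $K_Y=-D$. We are free to blow up nodes of $D$, since this does not change $Y-D$.

Take local coordinates $(a,b)$ at $p_{ij}$ with $D_0=\{a=0\}$. Then $a$ acts injectively on $F_0$, and $bF_0\subset aF_0$ by \eqref{restr}. So $b/a$ acts on $F_0$. Locally, $Y-D$ is obtained by adjoining $b/a$. Hence $F_0=\pi_*F$ for a pure sheaf $F$ whose support is a complete curve in $Y-D$. We have $\chi(F)=0$ and
$$\alpha:=c_1(F)=nH-\sum\mu_{ij}E_{ij},\qquad \alpha^2=rn^2-\sum\mu_{ij}^2=d-2,$$
where $H$ is the pullback of $\{y=0\}$.

Let $\Ss(\chi)$ be the moduli space of simple pure one-dimensional sheaves on $Y$, supported away from $D$, of class $\alpha$ and Euler characteristic $\chi$. It is a smooth algebraic space of pure dimension $\alpha^2+2$. It has the symplectic form $\tr(\eta_1\eta_2)\in H^2(Y,K_Y)=\cc$, where $\sigma$ is used to identify $F$ with $F\otimes K_Y$; see \cite{Mukai,RainsPoisson}. A sheaf with $\chi=0$ is \emph{stable} if every proper nonzero subsheaf has $\chi<0$.

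\begin{lemma}\label{open}
The map $M\rightarrow\Ss(0)$ is an open immersion, and its image consists of stable sheaves.
\end{lemma}
\begin{proof}
A subsheaf $F'\subset F$ has no sections, so $\chi(F')\leq0$. If equality holds, its direct image is $V'\otimes\Oo(-1)$ for a subspace $V'\subset\cc^n$ invariant under $A(x)$. Let $\mu'_{ij}$ be the order of $\det(A(x)|_{V'})$ at $x=-1/(u_ic_{ij})$. Compare the leading and constant coefficients of this determinant. By the choice of the $u_i$, we get $\sum_j\mu'_{ij}=\dim V'$ for each $1<i<k$.

Since $A(x)^{-1}$ has simple poles, the kernel of $A(x)|_{V'}$ at that point has dimension $\mu'_{ij}$. For $i=k-1$ the kernels of $A(x)$ are the eigenspaces of $A_{k-1}$. So $V'$ is spanned by eigenvectors of $A_{k-1}$. Removing the last factor and repeating, we find that $V'$ is invariant under all the $A_i$. Thus $F'=0$ or $F'=F$. So $F$ is stable, and in particular simple.

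The sheaf $F$ determines $A(x)$ up to conjugation. The same kernels then determine $A_{k-1},\ldots ,A_1$ in turn. Hence $M\rightarrow\Ss(0)$ is an injective morphism between smooth spaces of the same dimension, and so an open immersion.
\end{proof}

\begin{proposition}\label{forms}
On $M$, the Mukai form equals the Goldman form up to a nonzero constant that depends only on normalizations.
\end{proposition}
\begin{proof}
The map $\pi_*:\Ext^1(F,F)\rightarrow\Ext^1(F_0,F_0)$ is injective, because a splitting over $Y_0$ commutes with $b/a$. It is therefore enough to show that both Poisson bivectors push forward to Bottacin's bivector \cite{Bottacin}. This is the map
$$\theta_0:\Ext^1(F_0,F_0\otimes K_{Y_0})\rightarrow\Ext^1(F_0,F_0)$$
induced by $K_{Y_0}=\Oo(-D_0)\subset\Oo$.

\emph{The Mukai bivector.} By Grothendieck duality, a class $\phi$ in the source of $\theta_0$ is $R\pi_*\phi'$ for a unique $\phi':F\rightarrow L\pi^*F_0\otimes K_Y[1]$. The transpose of $\pi_*$ sends $\phi$ to the composite of $\phi'$ with the counit $L\pi^*F_0\rightarrow F$. The Mukai bivector composes this with $K_Y\subset\Oo_Y$. Under $R\pi_*$ the counit becomes the identity and the inclusion becomes $K_{Y_0}\subset\Oo$. So the result is $\theta_0(\phi)$.

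\emph{A formula for $\theta_0$.} The groups $\Ext^*(F_0,F_0)$ are the hypercohomology on $\pp^1$ of
$$\mathfrak{gl}_n\otimes\Oo\rightarrow\mathfrak{gl}_n\otimes\Oo(r),\qquad\phi\mapsto[\phi,A].$$
Tangent vectors are thus polynomials $\delta A$ of degree at most $r$, modulo $[\mathfrak{gl}_n,A]$. A covector is represented by a Laurent polynomial $\Xi$ such that $[\Xi,A]$ has no constant term. Its value on $\delta A$ is the constant term of $\tr(\Xi\,\delta A)$.

Write $f_\pm$ for the parts of $f$ of positive and negative degree. Twisting by $K_{Y_0}$ tensors the complex with $\Oo(-r)(-0-\infty)$, and there the covector is the \v Cech cocycle $(\Xi;[\Xi,A]_+,-[\Xi,A]_-)$. The map $\theta_0$ multiplies it by $y$, that is, by $A$. Subtract the coboundary of $((A\Xi)_+,(A\Xi)_+-A\Xi)$. What remains is $\delta A=A(\Xi A)_+-(A\Xi)_+A$. Modulo $[\mathfrak{gl}_n,A]$, this is the Sklyanin bivector
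$$\Pi_A(\Xi)=A\,R(\Xi A)-R(A\Xi)\,A,\qquad R(f)=\tfrac12(f_+-f_-).$$
For any Laurent polynomial $\Xi$, cancellation of the middle terms gives
\begin{equation}\label{mult}
\Pi_{A'A''}(\Xi)=\Pi_{A'}(A''\Xi)\,A''+A'\,\Pi_{A''}(\Xi A').
\end{equation}
In other words, multiplication of polynomials carries $\Pi\oplus\Pi$ to $\Pi$. For a linear polynomial $P+xQ$, only the terms $\Xi_0+\Xi_1x^{-1}$ of $\Xi$ contribute, and
$$2\,\Pi_{P+xQ}(\Xi)=(P\Xi_1Q-Q\Xi_1P)+x(P\Xi_0Q-Q\Xi_0P).$$
If $(e_l)$ is an orthonormal basis for the trace form, this is the bivector
\begin{equation}\label{linear}
\tfrac12\sum_l\,(e_lP\wedge e_lQ-Pe_l\wedge Qe_l),
\end{equation}
in which the first factors vary $P$ and the second factors vary $Q$. It is invariant under rescaling $Q$.

\emph{The Goldman bivector.} Put punctures $1$ and $k$ at the poles, and the others on the equator, separated by $r$ vertices. Join consecutive vertices by two edges, one on each side of the puncture between them. Call the holonomies $P_i,Q_i$, for $1<i<k$. Up to conjugation, $A(x)=\prod(P_i+u_ixQ_i)$.

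By \cite{FockRosly,AKM}, the Goldman bracket of gauge invariant functions is given by the sum over vertices of $\frac12\sum_{a<b}\sum_lX_a^l\wedge X_b^l$. Here $a,b$ run through the half-edges in cyclic order, and $X_a^l$ is the gauge action of $e_l$ on $a$. At each vertex, half-edges $1,2$ belong to one pair of edges and $3,4$ to the next. The cross terms $(X_1^l+X_2^l)\wedge(X_3^l+X_4^l)$ vanish on invariant functions, because $\sum_aX_a^l$ does. Up to the orientation convention, the remaining terms are the sum of \eqref{linear} over all pairs $(P_i,Q_i)$. By \eqref{mult}, this pushes forward to $\Pi_A$.
\end{proof}

\section{Integrality of the spectral curve}\label{sec-integral}

Put $p=d/2=1+\alpha^2/2$. Let $B\subset|\alpha|$ be the open set of curves disjoint from $D$. The Fitting support defines a map $\Ss(\chi)\rightarrow B$.

\begin{lemma}\label{isotropic}
The image in $B$ of each component of $\Ss(\chi)$ has dimension at least $p$.
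\end{lemma}
\begin{proof}
It suffices to show that the fibers are isotropic. The form $\tr(\eta_1\eta_2)$ is defined for any flat family of sheaves supported away from $D$, and it is additive in exact sequences of families. Consider a family with fixed support. Over a dense open subset of the base, it is filtered by flat families on the reduced components of the support. Each of these differs from a family on the normalization by finite length sheaves at the singular points, which are filtered by constant families. The form vanishes on constant families. It also vanishes on families pushed forward from a smooth curve, since $\Ext^2=0$ there.
\end{proof}

\begin{proposition}\label{integral}
The set $B$ contains an integral curve.
\end{proposition}
\begin{proof}
Let $F$ be a general point of a component of $M$. It is stable by Lemma \ref{open}.

Suppose $\alpha\cdot\Gamma<0$ for an integral curve $\Gamma$. Then $\Gamma$ lies in the support of $F$ and has negative square, so it is a $(-2)$-curve. Since $\chi(\Oo_\Gamma(-1),F)=-\alpha\cdot\Gamma>0$, Serre duality gives a nonzero map between these two stable sheaves, in one direction or the other. So $F=\Oo_\Gamma(-1)$, and we are done.

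Assume now that $\alpha$ is nef, so $p\geq1$. Write $|\alpha|=|P|+\Phi$, where $\Phi$ is the fixed part. Then $P$ is nef, and $P\neq0$ by Lemma \ref{isotropic}.

Suppose first that $\alpha^2=0$. Then $P^2=P\cdot\Phi=0$, so all members of $|\alpha|$ lie in fibers of a genus one fibration. The support of $F$ is connected and moves, so it lies in a smooth fiber. As $F$ is simple, the equation of that fiber annihilates it. A stable bundle of degree zero on a genus one curve has rank one. So the support is integral.

Suppose next that $\alpha^2>0$. Kawamata--Viehweg vanishing gives $h^0(\alpha-D)=p$. Since $h^0(\Oo_D)=1$ and $B\neq\emptyset$, we get $\dim|\alpha|=p$. By Lemma \ref{isotropic}, the support of $F$ is a general member of $|\alpha|$.

If $P^2>0$, the same count gives $\dim|P|=1+P^2/2$. Thus $0=\alpha^2-P^2=\alpha\cdot\Phi+P\cdot\Phi$. Both terms vanish, so $\Phi^2=0$, and $\Phi=0$ by the Hodge index theorem. If $|P|$ were composed with a pencil, say $P\equiv jE$, we would have $\dim|P|\leq j$. But $E^2$ is even and positive, so $1+j^2E^2/2>j$. Hence the general member is integral, by Bertini's theorem.

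If $P^2=0$, then $P=pE$ for the fiber $E$ of a genus one fibration, and $\Phi\neq0$. From $2p-2=\alpha^2\geq\alpha\cdot P=p\,E\cdot\Phi$ we get $E\cdot\Phi\leq1$. So the support of $F$ has a smooth reduced component $E$ whose intersection number with the rest is at most one. Let $F'$ be the largest subsheaf of $F$ supported on $E$, and $F''$ the largest pure quotient supported on $E$. The equation of the rest of the support maps $F''$ into $F'$, so $\chi(F'')-\chi(F')\leq1$. Stability requires $\chi(F')<0<\chi(F'')$, so this case does not occur.
\end{proof}

\begin{corollary}\label{irred}
We have $\dim|\alpha|=p$. The spaces $\Ss(\chi)$ are irreducible, and so is $M$.
\end{corollary}
\begin{proof}
Let $C\in B$ be integral. Then $\Oo_C(C)=\omega_C$ and $H^1(\Oo_Y)=0$, so $\dim|\alpha|=p$. If $p=0$, the curve $C$ is smooth. If $p>0$, then $\omega_C$ is globally generated, so $|\alpha|$ has no base points and its general member is smooth. The general fiber of $\Ss(\chi)\rightarrow B$ is therefore a component of the Picard scheme of a smooth connected curve. By Lemma \ref{isotropic}, every component of $\Ss(\chi)$ dominates $B$.
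\end{proof}

If $d=0$, it follows that $M$ is a point, and $(m,g)=(1,0)$. This proves Theorem \ref{birat} in that case.

\section{Reduction to the projective plane}\label{sec-plane}

Assume $d>0$, so that $g\geq1$. The class $\beta=\alpha/m$ is primitive and nef, with $\beta^2=2g-2$. It has degree zero on every component of $D$.

The form $\sigma$ orients the cycle $D$, which identifies $\Pic^0(D)$ with $\Gm$. Try to build a section of $(n/m)H$ on $D_0$, one side after another, with zeros of order $\mu_{ij}/m$ at the $p_{ij}$. On returning to the start, the $u_i$ cancel and the discrepancy is the factor $\zeta$. Thus $\Oo(\beta)|_D$ has class $\zeta^{\pm1}$, with a sign depending only on conventions.

Choose a line bundle $L=\Oo(\sum l_{ij}E_{ij})$ with $L\cdot\beta=-1$. Tensoring by $L$ is a symplectic isomorphism $\Ss(0)\cong\Ss(-m)$. Put $N=\beta+K_Y$.

\begin{lemma}\label{adjoint}
We have $h^0(N)=g$ and $h^1(N)=h^2(N)=0$. Some section of $N$ is not identically zero on $D$. If $g=1$, then $\zeta$ has order $m$.
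\end{lemma}
\begin{proof}
We have $\chi(N)=g$ and $h^2(N)=h^0(-\beta)=0$, so $N$ is effective. Contracting a $(-1)$-curve orthogonal to $\beta$ changes neither $H^0(N)$ nor the vanishing of its sections along the other curves. For the first two assertions we may therefore assume that there is no such curve, replacing $D$ by its image. Then $N$ is nef. Indeed, $N\cdot\Gamma<0$ would give $\Gamma^2<0$ and $K\cdot\Gamma<-\beta\cdot\Gamma\leq0$, so $\Gamma$ would be a $(-1)$-curve orthogonal to $\beta$.

Let $g\geq2$. Then $h^1(N)=0$ by Kawamata--Viehweg vanishing, and $N\cdot D=-D^2>0$ by the Hodge index theorem. If $N^2>0$, then $H^1(N-D)=0$, so $H^0(N)$ surjects onto $H^0(N|_D)$. The latter is nonzero because $\chi(N|_D)=N\cdot D>0$. If $N^2=0$, then $(N-D)\cdot N<0$. So $H^0(N-D)=0$, and restriction to $D$ is injective.

Let $g=1$. Then $\beta^2=N\cdot\beta=0$, so $N=j\beta$ with $j\geq0$, by the Hodge index theorem. Here $j$ is an integer because $\beta$ is primitive. As $D=(1-j)\beta$ is effective and nonzero, $N=0$. This proves the first two assertions.

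For the last one, return to $Y$ and let $j$ be the order of $\zeta$. Since $H^2(j\beta-D)=0$, the group $H^1(j\beta)$ surjects onto $H^1(\Oo_D)=\cc$. As $\chi(j\beta)=1$, we get $h^0(j\beta)\geq2$, and so $h^0(\alpha)\geq1+m/j$. But $h^0(\alpha)=2$ by Corollary \ref{irred}.
\end{proof}

Fix a component of $D$ on which some section of $N$ is not identically zero. It is a toric divisor. After a monomial change of coordinates in $SL_2({\mathbb Z})$, it corresponds to the line $y=0$ in $\pp^2$, with homogeneous coordinates $(x:y:z)$. After blowing up nodes of $D$, we have a birational morphism $\varpi:Y\rightarrow\pp^2$. It maps $D$, and all its exceptional curves, to the triangle $\Delta=\{xyz=0\}$. Let $\lambda\in\Pic^0(\Delta)$ be the line bundle whose pullback is $\Oo(-\beta)|_D$. It depends only on $\zeta$.

\begin{definition}
Let $Z=Z(m,g,\zeta)$ be the reduced moduli space of simple sheaves $G$ on $\pp^2$ of rank $m$, with $c_1=0$ and $c_2=mg$, which are locally free along $\Delta$ and satisfy $G|_\Delta\cong\lambda^{\oplus m}$. Let $Z_Y\subset Z$ be the open subset where $H^*(Y,\varpi^*G\otimes N)=0$.
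\end{definition}

Suppose $\eta_1,\eta_2\in\Ext^1(G,G)$ restrict to zero on $\Delta$. Lift $\eta_1$ to a class $\hat\eta_1\in\Ext^1(G,G(-\Delta))$, and put
$$\omega_Z(\eta_1,\eta_2)=\tr(\hat\eta_1\eta_2)\in H^2(\pp^2,K)=\cc .$$
This is independent of the lift because $\eta_2|_\Delta=0$. Neither $Z$ nor $\omega_Z$ depends on $Y$.

\begin{proposition}\label{extension}
The space $Z_Y$ is isomorphic to an open subset of $\Ss(-m)$, and $\omega_Z$ corresponds to the Mukai form.
\end{proposition}
\begin{proof}
Let $F\in\Ss(-m)$ satisfy $H^0(F)=0$. Then $\Ext^1(F,\Oo_Y)=H^1(F)^*$ has dimension $m$. Form the universal extension
\begin{equation}\label{univ}
0\rightarrow H^1(F)\otimes\Oo_Y\rightarrow\Gg\stackrel{q}{\rightarrow}F\rightarrow0 .
\end{equation}
The restriction $\Gg|_D$ is trivial. After twisting by $K_Y$, the connecting map $H^1(F)\rightarrow H^1(F)\otimes H^2(K_Y)$ is an isomorphism. Hence $H^*(\Gg(-D))=0$.

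Conversely, let $\Gg$ be locally free along $D$, with $\Gg|_D\cong\Oo_D^m$ and $H^*(\Gg(-D))=0$. Then $H^0(\Gg)=H^0(\Gg|_D)$. So $H^0(\Gg)\otimes\Oo\rightarrow\Gg$ is an isomorphism along $D$, and is therefore injective. Its cokernel $F$ is supported away from $D$. Twisting by $K_Y$ shows that $H^0(F)=0$, so $F$ is pure, and that the extension is the universal one. The two constructions are functorial and mutually inverse, and they work in families. In particular $F$ is simple exactly when $\Gg$ is.

Apply this to $\Gg=\varpi^*G(\beta)$ with $G\in Z_Y$. The sheaves $F$ obtained are those for which $H^0(F)=0$ and $\Gg(-\beta)$ is locally free along, and trivial on, each exceptional curve of $\varpi$. Indeed, such a sheaf descends through each blow-down. The value $c_2(G)=mg$ is forced by $0=\chi(\varpi^*G\otimes N)=mg-c_2(G)$. These conditions on $F$ are open, which proves the first assertion.

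The form $\omega_Z$ is unchanged by pullback and by twisting, so we may compute it with $\Gg$ and $D$. The subsheaf in \eqref{univ} is constant under deformation. So a deformation $\xi$ of $F$ induces the class $\eta=\tilde\xi q$, where $\tilde\xi\in\Ext^1(F,\Gg)$ satisfies $q\tilde\xi=\xi$. The equality $\Ext^1(F,\Gg)=\Ext^1(F,\Gg(-D))$ supplies the lift $\hat\eta$. By cyclicity of the trace,
$$\tr(\tilde\xi_1q\,\tilde\xi_2q)=\tr(q\tilde\xi_1\,q\tilde\xi_2)=\tr(\xi_1\xi_2).\qedhere$$
\end{proof}

It remains to show that the open sets $Z_Y$ are nonempty and meet one another.

\begin{proposition}\label{family}
There is an irreducible family of sheaves on $\pp^2$, depending only on $(m,g,\zeta)$, whose general member lies in $Z_Y$.
\end{proposition}
\begin{proof}
For $m\times m$ matrices $U,V$, let $G(U,V)$ be the cohomology of the ADHM monad $\Oo(-1)^m\rightarrow\Oo^{3m}\rightarrow\Oo(1)^m$ with maps
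$$\begin{pmatrix}x-zU\\ y-zV\\ z(VU-UV)\end{pmatrix}\qquad\mbox{and}\qquad\begin{pmatrix}-(y-zV)& x-zU& z\end{pmatrix}.$$
These sheaves form a flat family. They are torsion free of rank $m$, with $c_1=0$ and $c_2=m$. Isomorphisms between them correspond to simultaneous conjugations of $(U,V)$; see \cite[Theorem 2.1]{Nakajima}.

Suppose $U$ and $V$ are invertible. Then $G(U,V)$ is locally free along $\Delta$. On the lines $z=0$, $x=0$ and $y=0$ it is trivialized by the sections $(0,0,w)$, $(0,U^{-1}w,w)$ and $(-V^{-1}w,0,w)$ respectively. These agree at the two vertices on $z=0$. At the origin they differ by $VU(UV)^{-1}$.

Since $\zeta^m=1$, we can fix an invertible diagonal $U$ with distinct eigenvalues, and a permutation matrix $V$, such that $VU=\zeta^{\pm1}UV$. For the appropriate sign, $G(aU,bV)|_\Delta\cong\lambda^{\oplus m}$ for all $a,b\neq0$. For $b=0$ the monad splits, and
$$G(aU,0)=I_{z_1}\oplus\cdots\oplus I_{z_m},\qquad z_j=(aU_{jj}:0:1).$$

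Our family consists of the kernels $G$ of surjections
$$G(aU,bV)\rightarrow\bigoplus_{l=1}^{m(g-1)}\Oo_{q_l}.$$
Here $a\neq0$, $b$ is arbitrary, and the $q_l$ are distinct points of $\Gm^2$ at which $G(aU,bV)$ is locally free. The family is flat and irreducible, with $c_2=mg$. Its pullback to $Y$ is flat on the open set where $G$ is locally free at the centers of $\varpi$.

Take $b=0$ and the other parameters general. The points $z_j$ avoid the centers of $\varpi$. By our choice of the line $y=0$, they also avoid the base locus of $N$. By Lemma \ref{adjoint}, the sheaf $\bigoplus I_{z_j}\otimes N$ has $h^0=m(g-1)$ and no higher cohomology. Each general quotient $\Oo_{q_l}$ lowers $h^0$ by one. So $H^*(\varpi^*G\otimes N)=0$, and by semicontinuity the same holds for the general member of the family.

If $g\geq2$, this member with $b=0$ is simple. Indeed, an endomorphism acts on $G^{\vee\vee}=\Oo^m$ by a constant matrix preserving the $m+1$ hyperplanes defined at $z_1,\ldots ,z_m,q_1$, and these are in general position. Simplicity is an open condition. If $g=1$, then $\zeta$ has order $m$, so $(U,V)$ is irreducible and $G(aU,bV)$ is simple for $b\neq0$.
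\end{proof}

\begin{proof}[Proof of Theorem \ref{birat}]
By Lemma \ref{open}, Corollary \ref{irred} and Propositions \ref{forms}, \ref{extension} and \ref{family}, the variety $M$ is symplectically birational to the irreducible open set $Z_Y\subset Z$. Two such sets with the same $(m,g,\zeta)$ meet, by Proposition \ref{family}. So they are dense in the same component of $Z$.

If $g=1$, the sheaves $G(aU,bV)$ with $ab\neq0$ form an orbit of the torus of $\pp^2$, with finite stabilizer. It has dimension $2=d$, and $\omega_Z$ is invariant.

If $m=1$, the general member of our family is the ideal sheaf $I_\Sigma$ of a general set $\Sigma$ of $g$ points in $\Gm^2$, and $d=2g$. A deformation of $I_\Sigma$ is the composite of an element of $\Hom(I_\Sigma,\Oo_\Sigma)$ with the connecting map $\Oo_\Sigma\rightarrow I_\Sigma[1]$. By cyclicity of the trace, $\omega_Z$ is up to sign the Mukai form of $\Oo_\Sigma$. This is the sum of the forms $\sigma$ at the $g$ points.
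\end{proof}

\begin{remark}\label{canonical}
The map from $M$ to $Z$ is defined over any field containing $\cc$ and the eigenvalues, since each step of its construction is. The constants in Theorem \ref{birat} are complex numbers. If $\mu_{ij}=1$, we may take $L=\Oo(-E_{ij})$. The map to $\Sym^g(\Gm^2)$, written in the original coordinates $(x,y)$, then depends only on the $u_i$ and on the choice of this one eigenvalue. It does not depend on the labelling of the others.
\end{remark}

\section{Cutting the surface}\label{sec-cut}

We work over $\kk$, in one of two situations.

\smallskip
\noindent{\bf (I)} Condition \ref{vg} holds, $h\geq1$, $n\geq2$ and $d>2$. We cut $S$ along $h$ disjoint circles with connected complement. There is one piece, a sphere with $k+2h$ holes.

\smallskip
\noindent{\bf (II)} We are given $m,g\geq2$ and $\zeta$ with $\zeta^m=1$. Take $h=0$, $k=4$ and $n=(g+1)m$. Let $C_1,C_4$ be semisimple with multiplicities $(gm,m)$, and $C_2,C_3$ semisimple with multiplicities $(m,\ldots ,m)$. Choose complex eigenvalues realizing $\zeta$. Then $d=m^2(2g-2)+2$, so the invariants \eqref{invariants} are $(m,g,\zeta)$. We cut along a circle separating punctures $1,2$ from $3,4$. There are two pieces.

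\smallskip
To each circle attach $n$ ordered eigenvalues $t_l$, which appear as $t_l$ on one side and as $t_l^{-1}$ on the other. Let $T$ be the space of these parameters. In (I) it is $\Gm^{nh}$. In (II) the product of the $t_l$ is prescribed, and rescaling identifies $T$ with the diagonal torus of $SL_n$.

We need a criterion for the character varieties of the pieces to be nonempty. Consider $k'$ semisimple classes of rank $n$, the product of whose determinants is $1$. A \emph{part} is a choice of $n'>0$ eigenvalues from each class, with multiplicities $\mu'\leq\mu$, whose total product is $1$. The eigenvalues are \emph{generic} if $\mu$ is the only part. Put
$$\langle\mu',\mu''\rangle=(k'-2)n'n''-\sum\mu'_{ij}\mu''_{ij},\qquad r_i=n-\max_j\mu_{ij}.$$

\begin{proposition}[Simpson, Crawley-Boevey, Shaw]\label{DS}
Suppose that one class has distinct eigenvalues, that $\sum\dim C_i\geq2n^2-2$, and that $\sum_{j\neq i}r_j\geq n$ for all $i$. Suppose also that $\langle\mu',\mu''\rangle\geq2$ for any two parts with $\mu'+\mu''\leq\mu$. Then there is an irreducible local system on the punctured sphere with these classes.
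\end{proposition}
\begin{proof}
For generic eigenvalues this is Simpson's theorem \cite{SimpsonProducts}. It follows from \cite[Theorem 1.3]{CB} that $\mu$ defines a positive root of the associated star-shaped quiver. Put $p(\mu)=1+\langle\mu,\mu\rangle/2$. By \cite[Theorem 1.1]{CBS}, an irreducible solution then exists provided $p(\mu)>\sum p(\mu^a)$ for each decomposition of $\mu$ into $\ell\geq2$ parts. The difference of the two sides is $\sum_{a<b}\langle\mu^a,\mu^b\rangle-(\ell-1)$, which is positive.
\end{proof}

\begin{lemma}\label{pieces}
In both situations, the character varieties of the pieces are nonempty over the generic point of $T$.
\end{lemma}
\begin{proof}
In (I) there are two classes with distinct eigenvalues. Since $d>2$, there is a third nonscalar class. So the dimensions add up to at least $2(n^2-n)+2(n-1)=2n^2-2$, and the inequalities on the $r_i$ hold. A part contains $t_l$ if and only if it contains $t_l^{-1}$. By Condition \ref{vg}, its multiplicities at the original punctures are therefore $(n'/n)\mu$, and $n'$ is a multiple of $n/m$. Two parts as in Proposition \ref{DS} share no $t_l$, so their pairing is
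$$\frac{n'n''}{n^2}(d-2)\geq 2g-2\geq2 .$$

In (II) each piece has multiplicities $(gm,m)$, $(m,\ldots ,m)$ and $(1,\ldots ,1)$. Its eigenvalues are generic, because no proper subproduct of the $t_l$ is constant. The $r_i$ are $m$, $n-m$ and $n-1$. Finally,
$$\sum\dim C_i-(2n^2-2)=(m-1)\big((g-1)m-2\big)\geq0.\qedhere$$
\end{proof}

\begin{lemma}\label{connected}
In both situations, $M$ is nonempty and geometrically irreducible.
\end{lemma}
\begin{proof}
Glueing the pieces shows that $M\neq\emptyset$. Case (II) follows from Corollary \ref{irred}. Case (I) is contained in \cite{Shu}, and it can also be deduced from earlier point counts as follows.

Let $E(q)$ be the $E$-series of the stack of all local systems on $S$ with the given classes. The parts for $C_1,\ldots ,C_k$ are the vectors $j\mu/\ell$ with $1\leq j\leq\ell$, for some divisor $\ell$ of $m$. By the main theorem of \cite{Scognamiglio}, $q^{1-d/2}E(q)$ is the coefficient of $y^\ell$ in the plethystic exponential of $\sum_je_j(q)y^j$. Here $e_j$ is the same normalized series for generic classes with multiplicities $j\mu/\ell$.

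The corresponding generic variety is empty or connected \cite[Theorem 5.1.1]{HLRV}, of dimension $2+2bj^2$, where $b=(d-2)/(2\ell^2)\geq1$. So $e_j$ is zero or has leading term $q^{1+bj^2}$. For a nontrivial partition $\ell=\sum j_a$ we have $\sum(1+bj_a^2)<1+b\ell^2$. Hence $E(q)$ has degree at most $d-1$, and the coefficient of $q^{d-1}$ is at most $1$. So the stack has at most one component of dimension $d-1$. Each component of $M$ gives such a component.
\end{proof}

\section{Fenchel--Nielsen coordinates}\label{sec-FN}

Keep situation (I) or (II). Let $\widetilde M$ parametrize the points of $M$ which are irreducible on each piece and have distinct eigenvalues along each circle, together with orderings of these eigenvalues. By Lemmas \ref{pieces} and \ref{connected}, it is a Galois cover of a dense open subset of $M$. Its group $W$ is $S_n^h$ in (I) and $S_n$ in (II). Restriction to the pieces gives maps
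$$\widetilde M\rightarrow\widetilde B\rightarrow T,$$
where the fiber of $\widetilde B$ over $t$ is the product of the character varieties of the pieces. We work over a dense $W$-invariant open subset of $T$. Then $\widetilde B$ is irreducible, by Theorem \ref{birat}.

To glue the pieces, one chooses isomorphisms between matching eigenlines. So $\widetilde M\rightarrow\widetilde B$ is a torsor under a split torus $T'$, equal to $\Gm^{nh}$ in (I) and to $\Gm^n/\Gm$ in (II). Choose a rational section, and let $\tau$ denote the resulting twist coordinates.

The action of $T'$ is Hamiltonian with moment map $\log t$. The reduced spaces are the fibers of $\widetilde B\rightarrow T$, with their Goldman forms \cite{Goldman,AMM}. Let $\Omega_t$ be the volume form of these fibers. Contracting $\omega^{d/2}$ with the twist vector fields gives, up to a complex constant,
\begin{equation}\label{volume}
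\Omega=d\log t\wedge d\log\tau\wedge\Omega_t ,
\end{equation}
where $d\log t$ and $d\log\tau$ denote the invariant volume forms of $T$ and $T'$.

All skeleta below are those of total spaces over $\cc$, with the extra factor $d\log s$. On $\widetilde B$ we use the form $d\log t\wedge\Omega_t$. Let $\ttt$ and $\ttt'$ be the real cocharacter spaces of $T$ and $T'$. They are isomorphic representations of $W$, in which transpositions act as reflections.

\begin{lemma}\label{base}
The form on $\widetilde B$ is logarithmic. There is a $W$-equivariant PL homeomorphism $\Sk(\widetilde B)\cong\ttt\times\rr^e$ for some $e$, with $W$ acting trivially on $\rr^e$.
\end{lemma}
\begin{proof}
Each piece has an eigenvalue of multiplicity one. Apply Theorem \ref{birat} and Remark \ref{canonical} over $\kk(T)$. They show that the total space of $\widetilde B$ is birational to $\Gm\times T\times X$, where $\Gm$ is the $s$-line and $X$ is a product of one or two symmetric powers of $\Gm^2$. Our form becomes a constant multiple of the standard one. By Section \ref{sec-refined}, there is a PL homeomorphism
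$$\phi:\ttt\times\rr^e\rightarrow\Sk(\widetilde B)$$
under which the first projection is the equivariant map $v\mapsto v(t)$. The map $\phi$ itself need not be equivariant.

Let $w\in W$ be a transposition. We claim that $w$ fixes every point of $\Sk(\widetilde B)$ lying over its wall in $\ttt$. Each piece has an eigenvalue of multiplicity one which $w$ does not move. If $n\geq3$, take a third eigenvalue on the same circle. If $n=2$, we are in (I). Then take an eigenvalue on another circle or, if $h=1$, an eigenvalue of a nonscalar $C_i$.

Use these eigenvalues in Remark \ref{canonical}. The element $w$ only relabels eigenvalues, and leaves the local systems unchanged. So in the resulting model $\Gm\times T\times X$, it acts on $T$ alone, and the claim holds in that model. The skeleton and its map to $\ttt$ are intrinsic, so the claim is proved.

Let $\ttt_+$ be a closed Weyl chamber, and define
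$$\psi(w\xi,z)=w\,\phi(\xi,z)\qquad(w\in W,\ \xi\in\ttt_+,\ z\in\rr^e).$$
The stabilizer of $\xi$ is generated by the transpositions fixing $\xi$. So $\psi$ is well defined, by the claim. It is equivariant, bijective on each fiber over $\ttt$, and a PL homeomorphism over each closed chamber. Hence it is the required map.
\end{proof}

\begin{theorem}\label{FN}
In situations {\rm (I)} and {\rm (II)}, the variety $M$ is spherical over $\kk$.
\end{theorem}
\begin{proof}
By \eqref{volume} and Lemma \ref{rules}(a), the form on $\widetilde M$ is logarithmic and $\Sk(\widetilde M)=\Sk(\widetilde B)\times\ttt'$. The second coordinate is $\vartheta(v)=v(\tau)$.

An element $w\in W$ acts by $(b,\tau)\mapsto(wb,\,w(\tau)f_w(b))$, for a rational map $f_w$ from $\widetilde B$ to $T'$. Thus $w^{-1}\vartheta(wv)-\vartheta(v)$ is a PL function of the image of $v$ in $\Sk(\widetilde B)$. We may therefore replace the coordinate $\vartheta$ by its average
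$$\bar\vartheta(v)=\frac1{|W|}\sum_{w\in W}w^{-1}\vartheta(wv),$$
which is equivariant. With Lemma \ref{base}, this gives an equivariant PL homeomorphism
$$\Sk(\widetilde M)\cong(\ttt\oplus\ttt')\times\rr^e .$$
Transpositions act on the right side by rotations. Now apply Lemma \ref{rules}(b) and Theorem \ref{lange}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{reduction}, we may assume Condition \ref{vg}, and we must show that $M$ is spherical over $\kk$.

Suppose $h\geq1$. If $n=1$, then $M$ is $\Gm^{2h}$. If $n\geq2$ and $d=2$, then $h=1$ and all the classes are scalar. In that case $M$ parametrizes irreducible pairs whose commutator is a fixed root of unity, and these form a single orbit of $\Gm^2$. In both cases $M$ is a constant torus with an invariant form. All other cases with $h\geq1$ are in situation (I), and Theorem \ref{FN} applies.

Suppose $h=0$, and use Theorem \ref{birat} over $\kk$, as Remark \ref{canonical} allows. If $m=1$ or $g=1$, then $M$ is symplectically birational to $\Sym^g(\Gm^2)$ or to $\Gm^2$, and these are spherical. Otherwise it is symplectically birational to the variety of situation (II) with the same $(m,g,\zeta)$, and Theorem \ref{FN} applies again.
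\end{proof}

\section{Log Calabi--Yau compactifications}\label{sec-cy}

The dual complex of a log canonical pair means that of a dlt modification \cite{dFKX}.

\begin{corollary}\label{logcy}
Let $(\overline X,\partial)$ be a projective log canonical pair, with $\partial$ reduced and $K_{\overline X}+\partial\sim_{\mathbb Q}0$. Suppose that $\overline X-\partial$ contains $M^0$ as an open subset, with complement of codimension at least two. Then the dual complex of $(\overline X,\partial)$ is PL homeomorphic to $S^{d-1}$.
\end{corollary}
\begin{proof}
The form $\Omega$ is regular on $M^0$ and logarithmic, so ${\rm div}(\Omega)+\partial$ is effective. This divisor is ${\mathbb Q}$-linearly trivial, hence zero. So the pair is crepant birational to any normal crossings model with the divisor $-{\rm div}(\Omega)$. By \cite[Proposition 11]{dFKX}, its dual complex is $\Dref(M^0,\Omega)$.
\end{proof}

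Such pairs exist for all generic eigenvalues \cite[Theorem A]{SuCY}. For the classes considered by Simpson, $M$ itself has a dlt log Calabi--Yau compactification \cite{AB}. Its dual complex is homotopy equivalent to the ordinary dual boundary complex \cite{dFKX}, so we recover \cite[Theorem 1.1]{Simpson}.

For arbitrary classes the refinement is necessary: the ordinary dual boundary complex can be disconnected when nonclosed classes are prescribed \cite[\S 2.10]{HS}. Some restriction on the group is also necessary, since real projective spaces occur for adjoint symplectic groups \cite[Theorem D]{HS}. We have not addressed the comparison with the Hitchin map for nongeneric eigenvalues.

\end{document}
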